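\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\sub}{\subseteq}

\begin{document}

\title[Antichains in {$[t]^n$}]{Antichains in $[t]^n$: flatness, slow mixing and the failure of the Sperner property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that once $n$ is large, almost every antichain in $\{0,\dots,t-1\}^n$ has nearly all of its elements in a single layer, however large $t$ is. The proof exhibits a bottleneck in the lattice of antichains. It follows that Glauber dynamics on boxed partitions of large fixed dimension mixes exponentially slowly, which disproves a conjecture of Linde, Moore and Nordahl. It also follows that the lattice is not Peck for any $t\ge2$, so the theorems of Stanley and Proctor on products of two and three chains fail in high dimensions. A separate argument shows that the free distributive lattice on $n$ generators is not Sperner for large $n$. The main tools are a container lemma whose cost depends on the boundary of a set and not on its size, and a shift transformation.
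\end{abstract}

\maketitle

\section{Introduction}

Give $[t]^n=\{0,\dots,t-1\}^n$ the coordinatewise order, and let $\alpha([t]^n)$ be the number of its \emph{antichains}, that is, of subsets containing no two comparable elements. Write $|x|=\sum_ix_i$. The \emph{layer} $L_k=\{x:|x|=k\}$ is an antichain. Its size $\ell_k$ takes its largest value $\ell$ when $k$ is nearest to $m:=(t-1)n/2$.

Finding $\alpha([2]^n)$ is Dedekind's problem. Kleitman \cite{Kl} determined its logarithm asymptotically, and Korshunov \cite{Ko} and Sapozhenko \cite{Sa} determined the number itself; see \cite{JMP} for refinements. These last results rest on a structural fact: almost every antichain lies in one layer, apart from a few defects. Jenssen, Park and Sarantis \cite{JPS} recently established this fact, and the resulting asymptotics, for $t=3$. For arbitrary $t$, Falgas-Ravry, R\"aty and Tomon \cite{FRT} proved that
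\begin{equation}\label{eq:FRT}
\bigl(1+2^{-O(n)}\bigr)\ell\le\log\alpha([t]^n)\le\bigl(1+O(\log^3n/n)\bigr)\ell .
\end{equation}
(All logarithms are to base $2$.) In the theory of partitions and tilings, $n$ is fixed and $t\to\infty$. The purpose of this paper is to show that the one-layer structure survives even there, and to draw consequences from it.

We first explain why this regime needs a different approach. For $k=\lfloor m\rfloor$, the antichain
\begin{equation}\label{eq:step}
\{x\in L_{k+1}:x_1<t/2\}\cup\{y\in L_k:y_1\ge t/2\}
\end{equation}
is split between two layers, and its size is $(1-\Theta(1/(tn)))\ell$. Thus the expansion between consecutive layers tends to zero as $t\to\infty$, while their degrees stay bounded. Container lemmas such as \cite[Lemma 4.1]{JPS} require expansion at least inverse polynomial in the degree. Moreover, the entropy lost by taking the step in \eqref{eq:step} is far smaller than the entropy of the defects, which is visible in the lower bound of \eqref{eq:FRT}. An estimate for $\log\alpha([t]^n)$ whose relative error depends only on $n$ cannot detect such a step.

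\subsection{Main results and strategy}
Our first theorem has no restriction on $t$.

\begin{theorem}\label{thm:flat}
For every $\eps>0$ there is $n_0$ such that the following holds for all $n\ge n_0$ and all $t\ge2$. If $A$ is a uniformly random antichain of $[t]^n$, then with probability at least $1-\exp(-t^{n-2}/n^3)$ there is an integer $K$ with
\[|A\setminus L_K|\le\eps|A|\qquad\text{and}\qquad|K-m|\le\tfrac12+\eps t.\]
\end{theorem}

Antichains are the sets of maximal elements of downsets. Let $\cJ=\cJ([t]^n)$ be the lattice of downsets of $[t]^n$ under inclusion. One step of the \emph{Glauber dynamics} on $\cJ$ picks a uniform point $x\in[t]^n$, tosses a fair coin to decide whether to add or remove $x$, and does so if the result is a downset. The stationary distribution is uniform.

\begin{theorem}\label{thm:mix}
There is $n_0$ such that for all $t\ge n\ge n_0$, the Glauber dynamics on $\cJ([t]^n)$ has mixing time at least $\exp(t^{n-2}/n^3)$.
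\end{theorem}

The lattice $\cJ$ is graded by cardinality, with ranks $\cJ_r=\{D\in\cJ:|D|=r\}$. A graded poset is \emph{Sperner} if one of its ranks is a maximum antichain. It is \emph{Peck} if it is rank-symmetric and rank-unimodal and, for every $j$, no union of $j$ antichains is larger than the union of the $j$ largest ranks.

\begin{theorem}\label{thm:sperner}
There are $c>0$ and $n_0$ such that for all $n\ge n_0$:
\begin{enumerate}
\item[(a)] for every $t\ge2$, the lattice $\cJ([t]^n)$ is not Peck, and so has no symmetric chain decomposition;
\item[(b)] for $2\le t\le2^{cn}$, the lattice $\cJ([t]^n)$ is not Sperner.
\end{enumerate}
In particular, the free distributive lattice $\cJ([2]^n)$ is not Sperner.
\end{theorem}

Part (b) has a short direct proof. The other statements are derived from the next theorem. For $D\in\cJ$, let $\theta_k(D)$ be the proportion of points of $L_k$ that lie below a point of $D\cap L_{k+1}$. A family $\cF\sub\cJ$ is \emph{decreasing} if every downset contained in a member of $\cF$ belongs to $\cF$. Put $\eta=n^{-1/20}$, and call an integer $k$ \emph{central} if
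\[m-\tfrac12-\eta t\le k\le m+t.\]

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is $n_0$ such that for all $n\ge n_0$ and $t\ge2$, every central $k$ and every decreasing $\cF\sub\cJ$,
\[|\{D\in\cF:\eps\le\theta_k(D)\le1-\eps\}|\le\exp(-t^{n-2}/n^2)\,|\cF|.\]
If in addition $k\ge m-\frac12+\eps t$, then the same bound holds for $|\{D\in\cF:\theta_k(D)\ge\eps\}|$.
\end{theorem}

Three questions are left open. Our $n_0$ is very large, and we say nothing about $n=4$. For large $t$ we do not show that $L_K$ is exactly a middle layer. Finally, we do not know whether the restriction on $t$ in Theorem~\ref{thm:sperner}(b) is needed.

\subsection{Connection to high-dimensional partitions, tilings and Sperner theory}
A downset of $[t]^n$ is an $(n-1)$-dimensional partition in a box. Its boundary is a monotone surface, which projects to a tiling by rhombohedra. For $n=3$ these are lozenge tilings of a hexagon, whose limit shape \cite{CLP} has no flat piece parallel to the layers. Linde, Moore and Nordahl \cite{LMN} studied the model in all dimensions (see also \cite{La}). From simulations with $n=4$ they conjectured that it is rigid at large scales. Theorem~\ref{thm:flat} shows that in high dimensions the surface has a macroscopic facet which is flat on the scale of the lattice. For rigidity in other height function models, see \cite{Pe,AGP}.

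The Glauber dynamics mixes in polynomial time for $n\le3$ \cite{LRS,RT,Wi}. For $n>3$, Greenberg, Randall and Streib \cite{GRS} proved rapid mixing of a sufficiently biased version and noted that almost nothing was known without bias. It was conjectured in \cite{LMN} that the mixing time is, in our notation, $O(t^{n+1}\log t)$ for every fixed $n$. Heuristics based on mean curvature motion also predict polynomial mixing in every dimension; see \cite{LT}. The usual normalizations of the dynamics differ only by polynomial factors, so Theorem~\ref{thm:mix} refutes the conjecture.

Stanley \cite{St} used the hard Lefschetz theorem to prove that the downsets of a product of two chains form a Peck poset. Proctor \cite{Pr90}, settling a conjecture of Stanley, did the same for three chains. As far as we know, the Sperner property was undecided for general products of chains, and in particular for free distributive lattices. See \cite{Ea} for positive results on unimodality. For $t=2$ and large odd $n$, a failure of unimodality can already be read from Korshunov's description of typical antichains, so for $t=2$ the main content of Theorem~\ref{thm:sperner} is part (b).

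\subsection{Methods}
\subsubsection{Graph containers}
Consider a set $B\sub L_{k+1}$ with shadow $G$. We approximate $(B,G)$ at a cost that is small compared with $|G|-|B|$, even though this difference may be an arbitrarily small fraction of $|G|$. The first approximation reveals $(B,G)$ on a sparse random family of lines. This is related to the sparse exposure of Hadas and Peled \cite{HP}, and the lines are selected by min-wise hashing \cite{Br}. The refinement of this approximation, and the two cases in which it is used, follow Sapozhenko \cite{Sa} and Kleitman and Winston \cite{KW}.

We handle irregularity with edge weights based on the action of $\mathfrak{sl}_2$ on a product of chains \cite{Pr82}. They play the role of the degree condition in \cite{JPS} and of the nearly uniform flow in \cite{FRT}.

\subsubsection{The shift}
We never count the defects. Instead we remove a step by translating the part of the surface above it, which carries the defects along. This adapts the Peierls argument of Galvin and Kahn \cite{GK} for the hard-core model. The new difficulty is that the translation pushes part of the downset out through a face of the box, and the information lost there can be about $n$ times the gain. We show that the extra freedom created by the shift cancels this loss up to a sufficiently small error.

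\subsection{Organization}
Section~\ref{sec:prelim} collects standard tools, and Section~\ref{sec:iso} contains the isoperimetric estimates. The container lemma is proved in Section~\ref{sec:cont} and Theorem~\ref{thm:main} in Section~\ref{sec:shift}. Sections~\ref{sec:flat} and~\ref{sec:sperner} prove the remaining theorems. Two calculations are deferred to the appendices.

\section{Preliminaries}\label{sec:prelim}

From now on $n$ is large and $t\ge2$. Asymptotic notation refers to $n\to\infty$ and is \emph{uniform in $t$}. We have $\ell=\Theta(t^{n-1}/\sqrt n)$ (see Lemma~\ref{lem:slices}), and we set
\[\tau:=\frac{\ell}{tn}=\Theta(t^{n-2}n^{-3/2}),\qquad h:=\lfloor m+(t-1)n/10\rfloor .\]
Hoeffding's inequality, applied to $n-1$ of the coordinates, gives $\ell_h\le e^{-\Omega(n)}\ell$. The \emph{cost} of specifying an object is the logarithm of the number of possibilities for it. A cost of $O(n\log t)$ is negligible throughout, since it is $o(t^{n-2}/n^4)$. We often use $\binom N{\le z}\le(eN/z)^z$.

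We write $\e_i$ for the unit vectors, $N^-(S)$ for the set of lower neighbors of $S$ in the Hasse diagram, and $S_k$ for $S\cap L_k$. The notation $L_{<k}$, $L_{\ge k}$ and so on refers to unions of layers.

\subsection{Classical results for $[t]^n$}
The sequence $(\ell_k)$ is log-concave, and $[t]^n$ has the \emph{normalized matching property} \cite{An}: $|N^-(S)|/\ell_k\ge|S|/\ell_{k+1}$ for all $S\sub L_{k+1}$. So if $D$ is a downset, $A$ is its set of maximal elements and $\rho_k=|D_k|/\ell_k$, then
\begin{equation}\label{eq:tele}
\rho_k\ge\theta_k\ge\rho_{k+1}\qquad\text{and}\qquad|A_k|=(\rho_k-\theta_k)\ell_k .
\end{equation}
The map $D\mapsto D^*=\{(t-1)\mathbf 1-x:x\notin D\}$ is an order-reversing involution of $\cJ$.

\begin{lemma}[Clements and Lindstr\"om \cite{CL}]\label{lem:CL}
Among the subsets $S$ of a layer of $[t]^n$ that have a given size, the initial segment of the lexicographic order minimizes $|N^-(S)|$.
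\end{lemma}

\begin{lemma}[{\cite{MS}, \cite[Theorem 2.2]{FRT}}]\label{lem:crude}
We have $\log\alpha([s]^n)\le2s^{n-1}$ for all $s\ge1$. For $q\ge2$, there are at most $2^{O(\ell\log q/q)}$ antichains of size at most $\ell/q$ in $[t]^n$.
\end{lemma}

\subsection{Counting tools}
A vertex set in a graph is \emph{$r$-linked} if it becomes connected when vertices at distance at most $r$ are joined. We use the standard fact that, for fixed $r$, a graph of maximum degree $n$ has at most $n^{O(z)}$ $r$-linked sets of size $z$ containing a given vertex. The next observation is folklore.

\begin{observation}\label{obs:cover}
A graph has at most $2^z$ minimal vertex covers of size at most $z$.
\end{observation}
\begin{proof}
Repeatedly take the first edge not yet covered and name an endpoint that lies in the cover. By minimality this produces the whole cover, after at most $z$ binary choices.
\end{proof}

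\section{Isoperimetry}\label{sec:iso}

Call an integer $k$ \emph{admissible} if $m-\frac12-\eta t\le k\le h$, and put $\beta=\beta_k=2k+1-2m$, so that $\beta\ge-2\eta t$. Let $\Sigma_k$ be the Hasse diagram on $L_k\cup L_{k+1}$. We refer to its \emph{lower} and \emph{upper} vertices. Each vertex has at least $n/3$ coordinates that can be raised and at least $n/3$ that can be lowered. In particular, all degrees lie in $[n/3,n]$.

\begin{observation}\label{obs:box}
The vertices of $\Sigma_k$ in any product of intervals induce a connected graph.
\end{observation}
\begin{proof}
Let $v\ne z$ be two such vertices. If $v$ is lower then $v_i<z_i$ for some $i$, and if $v$ is upper then $v_i>z_i$ for some $i$. So $v$ has a neighbor in the product that is closer to $z$ in the $\ell^1$ norm.
\end{proof}

A \emph{cut} of $\Sigma_k$, or of a disjoint union of such graphs, is a function $f$ from the vertices to $\{0,1\}$ with $f(y)\ge f(x)$ on every edge $y<x$. Let $G$ and $B$ be the sets of lower and upper vertices where $f=1$, so that $N^-(B)\sub G$, and put
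\[g(f)=|G|-|B|.\]
The \emph{boundary} $\nabla f$ is the set of edges on which $f$ is not constant. The set $I=I_f$ consisting of $B$ and the lower vertices outside $G$ is independent, and $\nabla f$ is the set of edges with no endpoint in $I$. We call $f$ \emph{closed} if $I$ is a maximal independent set, or equivalently if every vertex has a neighbor with the same value. A closed cut is determined by either of $G$ and $B$. Every downset $D$ gives a closed cut $f_{D,k}$ of $\Sigma_k$, with
\[G=N^-(D_{k+1})\sub D_k,\qquad B=\{x\in L_{k+1}:N^-(x)\sub G\}\supseteq D_{k+1}.\]

For a cut of $\Sigma_k$ and a direction $i$, we have
\begin{equation}\label{eq:Q}
|\{y\in G:y+\e_i\notin B\}|=g(f)+|\{x\in B:x_i=0\}|,
\end{equation}
where $y+\e_i$ is allowed to leave $[t]^n$. Summing over $i$ gives
\begin{equation}\label{eq:edges}
|\nabla f|\le n\,g(f)+nt^{n-2}.
\end{equation}

\subsection{Expansion}
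Let $\ell'_j$ be the layer sizes of $[t]^{n-1}$, and let $m'=m-(t-1)/2$. The following estimate is proved in Appendix~\ref{app:slices}.

\begin{lemma}\label{lem:slices}
There are $A_0=\Theta(t^{n-2}/\sqrt n)$ and $A_2=\Theta(A_0/(t^2n))$ such that
\[\ell'_j=A_0-\tfrac12A_2(j-m')^2+O(A_0/n^2)\qquad\text{for }|j-m'|\le3t.\]
In particular, $\ell_k=(1+O(1/n))tA_0=(1+O(1/n))\ell$ for $|k-m|\le2t$.
\end{lemma}

The next lemma is a version of \cite[Lemma A.5]{JPS} that is uniform in $t$, and it uses the same compression.

\begin{lemma}\label{lem:iso}
There is $\tau'=\Theta(\tau)$ such that for every central $k$ and every $B\sub L_{k+1}$ of size $\theta\ell_{k+1}$,
\[|N^-(B)|-|B|\ge\tau'\Bigl(\frac{\theta(1-\theta)}2+\frac{\theta\beta}t-O(1/n)\Bigr).\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:CL} we may assume that $B$ consists of all $x\in L_{k+1}$ with $x_1<s$ and a proportion $a\in[0,1]$ of those with $x_1=s$, where $0\le s\le t-1$. Apply the normalized matching property in each slice $\{x_1=j\}$ and sum. The sum telescopes, giving
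\[|N^-(B)|-|B|\ge(1-a)\ell'_{k+1-s}+a\,\ell'_{k-s}-\ell'_{k+1}.\]
Put $z=s+a$. Since $k+1-m'=(t+\beta)/2$, Lemma~\ref{lem:slices} shows that the right side equals
\[\tfrac12A_2\bigl(z(t-z)-a(1-a)+z\beta\bigr)+O(A_0/n^2).\]
As $t\ge2$, we have $z(t-z)\ge2a(1-a)$. Also $z/t=\theta+O(1/n)$. Take $\tau'=A_2t^2/2$.
\end{proof}

We also need a well-spread fractional matching. Given edge weights $p_e$, write $p(v)$ for the total weight at a vertex $v$, and call $e$ \emph{heavy} if $p_e\ge1/(50n)$. The proof of the next lemma is in Appendix~\ref{app:weights}.

\begin{lemma}\label{lem:weights}
For admissible $k$, there are weights $0\le p_e\le12/n$ on the edges of $\Sigma_k$ with the following properties.
\begin{enumerate}
\item[(a)] $p(x)=1$ for every upper vertex $x$.
\item[(b)] The excess $\Delta_k:=\sum_{y\in L_k}\max\{p(y)-1,0\}$ is $O(\eta\tau)$. It is $O(n^{-1/4}\tau)$ if $k\ge m$, and at most $e^{-\Omega(n)}\tau$ if $k\ge m+t$.
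\item[(c)] Each vertex $v$ has disjoint sets $P^+,P^-\sub\{3,\dots,n\}$ of size $\lfloor n/30\rfloor$, depending only on $k$ and $(v_3,\dots,v_n)$, such that $v_i<t-1$ on $P^+$ and $v_i>0$ on $P^-$. Every path of length at most $8$ from $v$, whose steps raise distinct coordinates in $P^+$ and lower distinct coordinates in $P^-$, consists of heavy edges.
\end{enumerate}
\end{lemma}

\subsection{Contours}
Link two edges of $\nabla f$ if they lie on a common $6$-cycle. The connected components of this relation are the \emph{contours} of $f$. The endpoints of the edges of a contour form a $3$-linked set. We say that $f$ is \emph{rooted in} a vertex set $R$ if every contour has an endpoint in $R$. The first part of the next lemma uses the cycle space in the manner of Tim\'ar \cite{Ti}.

\begin{lemma}\label{lem:contour}
Every contour $\Gamma$ of a cut of $\Sigma_k$ is the set of edges leaving some vertex set $U$. If $|\Gamma|\le t/100$, then we can take $|U|\le16|\Gamma|^2$.
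\end{lemma}
\begin{proof}
Each $6$-cycle contains an even number of edges of $\Gamma$. So for the first claim it suffices to show that $6$-cycles generate the cycle space over $\mathbb F_2$. Fix a vertex $z$. Given a nonempty subgraph with even degrees, let $v$ be a non-isolated vertex of it farthest from $z$. By symmetry, say $v$ is lower. In the subgraph $v$ has two neighbors $v+\e_i$ and $v+\e_l$, and both are closer to $z$. Since $|z|\le|v|+1$, some $j$ has $v_j>z_j$. Add the cycle
\[v,\quad v+\e_i,\quad v+\e_i-\e_j,\quad v+\e_i+\e_l-\e_j,\quad v+\e_l-\e_j,\quad v+\e_l .\]
This lowers the degree of $v$, and otherwise involves only vertices closer to $z$. Repeating the operation empties the subgraph.

Now let $|\Gamma|\le t/100$, let $z$ be an endpoint of an edge of $\Gamma$, and put $r=4|\Gamma|$. All endpoints of $\Gamma$ lie in the open ball $\{v:\|v-z\|_\infty<r\}$. There are at least three indices $i$ with $z_i+r\le t-1$ and at least three indices $j$ with $z_j\ge r$. The sphere $\{v\in V(\Sigma_k):\|v-z\|_\infty=r\}$ is the union of the corresponding faces $v_i=z_i+r$ and $v_j=z_j-r$. Each face is connected by Observation~\ref{obs:box}, and for $i\ne j$ these two faces share the vertex $z+r\e_i-r\e_j$. Hence the sphere is connected, and we may take $U$ to be the side of $\Gamma$ that avoids it.

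A vertex outside the ball is joined to the sphere by a path that avoids the open ball, so $U$ lies in the open ball. Fix $i\ne j$ as above. From each vertex of $U$, walk by alternately raising coordinate $i$ and lowering coordinate $j$ until the sphere is reached. Each walk has at most $4r$ steps and uses an edge of $\Gamma$, and each edge lies on at most $4r$ of the walks. So $|U|\le4r|\Gamma|$.
\end{proof}

\section{Graph containers}\label{sec:cont}

Let $\cK$ be a nonempty set of admissible integers, let $\Sigma$ be the disjoint union of the graphs $\Sigma_k$ for $k\in\cK$, and let $\Delta=\sum_{k\in\cK}\Delta_k$.

\begin{lemma}\label{lem:cont}
Let $M\ge\max\{\Delta,\ |\cK|t^{n-2}/n^3\}$, and let $R\sub V(\Sigma)$ have size at most $n^{20}M$. There is a family $\cC$ of at most $2^{O(M\log n/\sqrt n)}$ vertex sets, each inducing a graph of maximum degree at most $\sqrt n$, with the following property. For every closed cut $f$ rooted in $R$ with $g(f)\le M$, some $C\in\cC$ satisfies
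\begin{equation}\label{eq:cont}
I_f\sub C\qquad\text{and}\qquad|C\setminus I_f|\le g(f)+\Delta+O(M/\sqrt n).
\end{equation}
\end{lemma}

We call $C$ a \emph{container} for $f$. Since $I_f$ is maximal, no vertex of $C\setminus I_f$ is isolated in $\Sigma[C]$. Since every edge of $\Sigma[C]$ meets $C\setminus I_f$, there are $O(nM)$ non-isolated vertices. Consequently,
\begin{equation}\label{eq:cheap}
\text{given $C$, a subset of $C\setminus I_f$ of size at most $M/(10\log n)$ costs at most $M/2$.}
\end{equation}

\subsection{Proof of Lemma~\ref{lem:cont}}
Let $f$ be as in the lemma and put $I=I_f$. We construct $C$ in four steps and bound the cost of each. By \eqref{eq:edges} and Lemma~\ref{lem:weights},
\begin{equation}\label{eq:budget}
|\nabla f|\le2n^4M,\qquad\sum_{e\in\nabla f}p_e=\sum_{y\in G}p(y)-|B|\le g(f)+\Delta\le2M.
\end{equation}
In particular, $\nabla f$ has $O(nM)$ heavy edges.

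\medskip\noindent\textit{Step 1: an approximation with $O(M)$ errors.}
A \emph{line} is the set of vertices of some $\Sigma_k$ with given coordinates $v_3,\dots,v_n$. Lines are connected, and there are at most $n^3M$ of them. The \emph{options} of a vertex $v$ are the vertices obtained from it by raising four coordinates in $P^+$ and lowering four in $P^-$. They lie on $\Theta(n^8)$ distinct lines, and this set of lines depends only on the line of $v$.

Give the lines independent uniform labels in $[0,1]$, and let $\pi(v)$ be the option of $v$ whose line has the smallest label. Call a line \emph{used} if it contains some $\pi(v)$. A given line contains options of vertices from at most $n^8$ lines, so it is used with probability at most
\[n^{-7}+n^8(1-n^{-7})^{\Omega(n^8)}\le2n^{-7}.\]

Put $\tilde f=f\circ\pi$ and $X=\{v:\tilde f(v)\ne f(v)\}$. Join each $v$ to $\pi(v)$ by a path of length $8$ as in Lemma~\ref{lem:weights}(c). If $v\in X$, then its path contains a heavy edge of $\nabla f$. An edge lies on $O(n^7)$ directed paths of length $8$, and each of these is chosen with probability $O(n^{-8})$ because $\pi(v)$ is a uniformly random option. Hence $\E|X|=O(M)$.

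Let $Z$ be the set of edges of $\nabla f$ that lie inside used lines, and let $z=\lceil M/n^2\rceil$. By Markov's inequality, with probability at least $1/2$ we have $|X|=O(M)$ and $|Z|\le z$, and at most $z$ lines are used. There are at most $2^{2t^n}$ cuts, so some fixed list of $2t^n+1$ labelings contains such a labeling for every $f$. We specify one from the list, at negligible cost.

The function $\tilde f$ is now determined by $Z$ and one bit for each used line. To specify $Z$, take each contour that meets $Z$ and traverse a spanning tree of its linking relation, starting at a vertex of $R$. Record the starting vertex, and the displacement to each successive new edge of $Z$. The starting vertices cost $O(z\log n)$, since $|R|\le n^{22}z$. The displacements form an integer vector with at most $zn$ entries and $\ell^1$ norm $O(|\nabla f|)=O(n^6z)$, so they cost $O(zn\log n)$. The directions of the edges and the division into contours cost $O(z)$. Altogether $\tilde f$ costs $O(M\log n/n)$.

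\medskip\noindent\textit{Step 2: locating the errors.}
Let $W$ consist of $R$ and the endpoints of all edges on which $\tilde f$ is not constant. This set is known, and $|W|\le|R|+2|\nabla f|+2n|X|\le n^{O(1)}M$. Among the endpoints of $\nabla f$ at distance more than $3$ from $W$, choose a maximal set $T$ with pairwise distances more than $6$.

Let $v\in T$. Then $\tilde f$ is constant on the ball of radius $3$ around $v$. On the other hand, $v$ lies on a boundary edge $y<x$. As $f$ is closed, $y$ has a neighbor in $B$, all of whose neighbors have value $1$. Similarly $x$ has a neighbor outside $G$, all of whose neighbors have value $0$. So the ball contains at least $n/3$ vertices of $X$. The balls are disjoint, and therefore $|T|=O(M/n)$.

Every endpoint of $\nabla f$ is within distance $6$ of $T\cup W$. Since contours are $3$-linked and meet $R$, every $15$-linked component of $T$ has a vertex within distance $15$ of $W$. We specify one such vertex for each component, then the sizes of the components, and then the components. This costs $O(M\log n/n)$. Every vertex of $X$ is within distance $8$ of $\nabla f$, so we now know a set of size $n^{O(1)}M$ that contains all neighbors of $X$.

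\medskip\noindent\textit{Step 3: a superset of $I$.}
Let $\tilde I$ consist of the upper vertices with $\tilde f=1$ and the lower vertices with $\tilde f=0$, so that $I\triangle\tilde I=X$. While some $v\in I$ has more than $\sqrt n$ neighbors in $\tilde I$, record $v$ and delete these neighbors from $\tilde I$. The deleted vertices lie in $X\setminus I$, so $O(M/\sqrt n)$ vertices are recorded. By Step 2 they cost $O(M\log n/\sqrt n)$.

Let $C_0$ be the set of vertices with at most $\sqrt n$ neighbors in the final $\tilde I$. Then $I\sub C_0$. By Lemma~\ref{lem:weights}(c), each $v\in C_0\setminus I$ sends at least $n/40$ heavy edges to vertices outside $\tilde I$. Each of these edges lies in $\nabla f$ or ends in $I\setminus\tilde I\sub X$. There are $O(nM)$ such edges, so $|C_0\setminus I|=O(M)$.

\medskip\noindent\textit{Step 4: reducing the degrees.}
Start with $C=C_0$. While $\Sigma[C]$ has a vertex of degree more than $\sqrt n$, take the first such vertex $v$ in a fixed order. If $v\in I$, record $v$ and delete its neighbors from $C$. Otherwise delete $v$. The final $C$ contains $I$ and is determined by the recorded set. That set consists of $O(M/\sqrt n)$ of the $O(nM)$ non-isolated vertices of $\Sigma[C_0]$, so it costs $O(M\log n/\sqrt n)$.

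\medskip
It remains to prove the bound in \eqref{eq:cont}. Let $S$ be the set of upper vertices of $C$, so that $C\setminus I=(G\cap C)\cup(S\setminus B)$. Each $v\in C\setminus I$ sends weight at least $p(v)-12/\sqrt n$ to vertices outside $C$. These edges lie in $\nabla f$, and none is counted twice. By the identity in \eqref{eq:budget},
\[\sum_{y\in G\cap C}p(y)+|S\setminus B|\le\sum_{y\in G}p(y)-|B|+O(M/\sqrt n).\]
Thus $|S\setminus B|\le|G\setminus C|+\Delta-|B|+O(M/\sqrt n)$. Adding $|G\cap C|$ to both sides completes the proof.\qed

\subsection{Downsets above a layer}
Our first application will control the information lost at a face of the box.

\begin{lemma}\label{lem:floor}
Let $m\le j\le m+3t$. For a downset $E\supseteq L_{<j}$, put $g(E)=\sum_{k=j}^hg(f_{E,k})$. Each summand is nonnegative and $g(E)\le\ell$. The number of such $E$ with $g(E)=g$ is at most
\[2^{\,\ell_j+O(\ell n^{-6/5})-\Omega(g/\log n)}.\]
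\end{lemma}
\begin{proof}
Nonnegativity follows from the normalized matching property. Let $\cK=\{j,\dots,h\}$ and let $f$ be the union of the cuts $f_{E,k}$. Write $G_k$ and $B_{k+1}$ for the two sets of $f_{E,k}$, and put $B_j=L_j$. Then
\begin{equation}\label{eq:sandwich}
G_k\sub E_k\sub B_k\quad(j\le k\le h),\qquad\sum_{k=j}^h(|B_k|-|G_k|)\le\ell_j-g .
\end{equation}
In particular $g\le\ell$.

We first specify $E\cap L_{>h}$, which by \eqref{eq:tele} has at most $\ell_h$ maximal elements. We also specify $E\cap(2\mathbb Z)^n$, which is a downset of a copy of $[\lceil t/2\rceil]^n$. By Lemma~\ref{lem:crude}, these cost at most $e^{-\Omega(n)}\ell$.

Let $R$ be the set of lower vertices $y$ of $\Sigma$ for which some downset with the given trace on $(2\mathbb Z)^n$ contains $y$ and misses an upper neighbor of $y$. Then $f$ is rooted in $R$. The points $y$ and $y+a\mathbf 1$ with $a\ge2$ cannot both lie in $R$, because the point of $(2\mathbb Z)^n$ between $y+\mathbf 1$ and $y+2\cdot\mathbf 1$ would be both outside and inside the trace. So $|R|\le2nt^{n-1}$. Lemma~\ref{lem:weights}(b) gives $\Delta=O(\ell n^{-5/4})$. We may therefore apply Lemma~\ref{lem:cont} with $M=\max\{g,\ell n^{-6/5}\}$, and specify a container $C$ at cost $o(M/\log n)$.

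\medskip\noindent\textit{Case 1: $C\setminus I_f$ has at most $M/(10\log n)$ lower vertices.}
By \eqref{eq:cheap} these cost at most $M/2$, and they determine $f$. By \eqref{eq:sandwich}, $E$ then costs at most $\ell_j-g$. The sum is at most $\ell_j+\ell n^{-6/5}-M/2$.

\medskip\noindent\textit{Case 2: otherwise.}
As $\Delta=o(M/\log n)$, \eqref{eq:cont} shows that $C\setminus I_f$ has at most $g-M/(20\log n)$ upper vertices. Let $S_k\supseteq B_k$ be the set of upper vertices of $C$ in $\Sigma_{k-1}$, and put $S_j=L_j$. For $k=h,h-1,\dots,j$ in turn, the set $G_k$ is already known, and we ask of each point of $S_k\setminus G_k$ whether it lies in $E$. By \eqref{eq:sandwich}, this determines $E$ with at most $\ell_j-M/(20\log n)$ binary questions.
\end{proof}

\begin{corollary}\label{cor:face}
Let $k$ be central, let $i$ be a direction, and let $S\sub\{x\in L_{k+1}:x_i=0\}$. As $D$ ranges over the downsets with $\{x\in D_{k+1}:x_i=0\}\sub S$, the set $\{x\in D:x_i=0,\ |x|>k\}$ takes at most $2^{|S|+O(\tau n^{-1/5})}$ values.
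\end{corollary}
\begin{proof}
Identify the face $\{x_i=0\}$ with $[t]^{n-1}$, and note that $0\le k+1-m'\le3t$. By Lemma~\ref{lem:floor} in dimension $n-1$, summed over $g$, the part of the face in $L_{\ge k+1}$ has at most $2^{\ell'_{k+1}+O(\tau n^{-1/5})}$ downsets. Each set being counted gives $2^{\ell'_{k+1}-|S|}$ of them, by adding arbitrary points of layer $k+1$ outside $S$, and no downset arises twice.
\end{proof}

\section{Removing a step -- proof of Theorem~\ref{thm:main}}\label{sec:shift}

Fix a central $k$ and a decreasing family $\cF$, and write $f_D=f_{D,k}$. Let $R_0$ be the set of vertices of $\Sigma_k$ with a coordinate in $\{0,t-1\}$, so $|R_0|\le4nt^{n-2}$. We say that a closed cut $f$ of $\Sigma_k$ \emph{fits} $D$ if
\[\nabla f\sub\nabla f_D\qquad\text{and}\qquad f=f_D\text{ on }R_0 .\]
In that case,
\begin{equation}\label{eq:fit}
\text{every edge $y<x$ of $\nabla f$ has $y\in N^-(D_{k+1})\sub D$ and $x\notin D$.}
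\end{equation}

\begin{lemma}\label{lem:peierls}
Let $g\ge\tau/\log n$, and let $R\sub V(\Sigma_k)$ have size at most $n^{20}g$. At most $2^{-\Omega(g/\log n)}|\cF|$ members of $\cF$ are fitted by a closed cut $f$ that is rooted in $R$ and has $g(f)=g$.
\end{lemma}

We first derive the theorem. The cut $f_D$ may have far too many small contours to be rooted in a small set, so we erase them.

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Lemma~\ref{lem:peierls}]
Let $D$ be a downset counted in the theorem. We claim that every cut $f$ differing from $f_D$ at $O(\ell/n)$ vertices satisfies
\begin{equation}\label{eq:gain}
g(f)=\Omega_\eps(\tau)\qquad\text{and}\qquad|\nabla f|\le n^3g(f).
\end{equation}
If $g(f)<\tau$, then the normalized matching property and Lemma~\ref{lem:slices} give $|B|/\ell_{k+1}=\theta_k(D)+O(1/n)$. The first bound now follows from Lemma~\ref{lem:iso}, because $\beta/t\ge-2\eta$ in general and $\beta/t\ge2\eps$ in the second part of the theorem. The second bound follows from the first and \eqref{eq:edges}.

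A \emph{component} of a cut $f$ is a component of $\Sigma_k-\nabla f$. Flipping the value of $f$ on a component disjoint from $R_0$ deletes at least one edge from $\nabla f$, adds none, and leaves the values on the remaining boundary edges unchanged. So it takes a closed cut that fits $D$ to another one.

Let $\gamma_j=2^jn^4$ and $f_0=f_D$. If $g(f_j)\ge\ell/\gamma_j^4$, stop. Otherwise obtain $f_{j+1}$ from $f_j$ by flipping, one at a time, components that are disjoint from $R_0$ and have size at most $\gamma_{j+1}^3$, until none is left. If $f_j$ satisfies \eqref{eq:gain}, this changes at most
\[\gamma_{j+1}^3|\nabla f_j|\le8n^3\ell/\gamma_j=8\ell/(2^jn)\]
vertices. By induction all the $f_j$ satisfy \eqref{eq:gain}. Hence the process stops at some $j=O(\log(tn))$. Put $f=f_j$ and $g=g(f)$.

If $j=0$, take $R=V(\Sigma_k)$, which has size at most $2n^{16}g$. Suppose $j\ge1$. Since $\tau/\log n\le g(f_{j-1})<\ell/\gamma_{j-1}^4$ and $\gamma_{j-1}\ge n^4$, we have $\gamma_j^3\le t/100$. We claim that every contour $\Gamma$ of $f$ with $|\Gamma|\le\gamma_j$ has an endpoint in $R_0$. By Lemma~\ref{lem:contour}, $\Gamma$ is the set of edges leaving a set $U$ of size at most $16\gamma_j^2\le\gamma_j^3$. This set is a nonempty union of components of $f$, so it meets one of the faces $\{v_i=0\}$ or $\{v_i=t-1\}$. The vertices of $\Sigma_k$ in this face induce a connected graph, and by Lemma~\ref{lem:slices} there are more than $t>|U|$ of them. So the face contains an edge of $\Gamma$, as claimed.

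Let $R$ consist of $R_0$ and one endpoint from each contour with more than $\gamma_j$ edges. Then $f$ is rooted in $R$ and $|R|\le n^{20}g$. We have chosen at most $n^3g/\gamma_j$ vertices out of at most $2\gamma_j^4g$, so $R$ costs $O(n^3g\log\gamma_j/\gamma_j)=O(g\log n/n)$.

Now sum the bound of Lemma~\ref{lem:peierls} over $j$, over $R$, and over all $g\le\ell$ with $g=\Omega_\eps(\tau)$. The total is at most $2^{-\Omega_\eps(\tau/\log n)}|\cF|\le\exp(-t^{n-2}/n^2)|\cF|$.
\end{proof}

\subsection{Set-up for the proof of Lemma~\ref{lem:peierls}}

\begin{lemma}\label{lem:shift}
Let $f$ fit $D$, let $i$ be a direction, and put $Q=\{y\in G:y+\e_i\notin B\}$. Then $Q\sub D$, and there is a set $X=X(D,f,i)\sub D\setminus Q$ such that every set $D'=D\setminus(X\cup Q')$ with $Q'\sub Q$ has the following properties.
\begin{enumerate}
\item[(a)] $D'$ is a downset.
\item[(b)] If $x\in D$ and $x_i>0$, then $x-\e_i\in D'$.
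\item[(c)] $D$ is determined by $D'$, $f$, $i$ and the set $\{x\in D:x_i=0,\ |x|>k\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Extend $f$ to $[t]^n$ by giving each point outside $\Sigma_k$ the value of a vertex of $\Sigma_k$ comparable with it, chosen by a fixed rule. For $z\le z'$ we have
\begin{align}
f(z)&=f(z')&&\text{if $z'\in D$ and $|z|\ge k$,}\label{eq:P1}\\
f(z)&=f(z')&&\text{if $z\notin D$ and $|z'|\le k+1$.}\label{eq:P2}
\end{align}
Indeed, in the first case the vertices of $\Sigma_k$ below $z'$ induce a connected graph, and by \eqref{eq:fit} it has no boundary edge. In the second case the same holds for the vertices above $z$.

A \emph{column} is a set of $t$ points that differ only in coordinate $i$. Call $z\in D$ a \emph{top} if $z+\e_i\notin D$. Let $X$ be the set of tops $z$ such that either
\[|z|>k\ \text{ and }\ f(z)=1,\qquad\text{or}\qquad|z|\le k,\ \ z_i<t-1\ \text{ and }\ f(z+\e_i)=1 .\]
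Every $y\in Q$ is a top. This follows from \eqref{eq:fit} if $y_i<t-1$, and from $f_D(y)=f(y)=1$ if $y_i=t-1$. Clearly $Q\cap X=\emptyset$. Since only tops are removed, (b) holds.

For (a) it suffices to show that if $z\in X\cup Q$ and $z'=z+\e_l\in D$, then $z'\in X$. Here $l\ne i$, and $z'$ is a top. If $|z|\ge k$, then $f(z)=1$, so $f(z')=1$ by \eqref{eq:P1}. If $|z|<k$, then $f(z+\e_i)=1$, so $f(z'+\e_i)=1$ by \eqref{eq:P2}. In both cases $z'\in X$.

For (c) we recover $D$ column by column. In a column meeting $Q$ the top is known. Among the other columns, call one \emph{exceptional} if it is contained in $L_{\le k}\cap D$ or in $L_{>k}\setminus D$. Nothing is removed from these. Those of the first kind can be recognized from $D'$, and those of the second kind from the given part of the face $\{x_i=0\}$.

In any remaining column, let $v$ be the point with $|v|$ nearest to $k+1$. We claim that a point was removed from the column if and only if $f(v)=1$, which proves (c). Suppose the column has a top $z$. If $|z|>k$, then $f(z)=f(v)$ by \eqref{eq:P1}. If $|z|\le k$, then $z_i<t-1$, and $f(z+\e_i)=f(v)$ by \eqref{eq:P2}. Suppose instead that the column is disjoint from $D$. Its least point $z$ has $|z|\le k$, so there is $y\in L_k$ with $y\ge z$ and $y_i=0$. Then $y\in R_0\setminus D$, and \eqref{eq:P2} gives $f(v)=f(z)=f(y)=f_D(y)=0$.
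\end{proof}

\subsection{Proof of Lemma~\ref{lem:peierls}}
Apply Lemma~\ref{lem:cont} with $\cK=\{k\}$ and $M=g$, noting that $\Delta=O(\eta\tau)=o(g/\log n)$. For each $D$ being counted, fix a cut $f$ as in the statement and a container $C$ for it. Let $S=C\cap L_{k+1}$ and $b=|S\setminus B|$. We choose a direction $i$, and declare at least half of the $2^{|Q|}$ downsets $D'$ from Lemma~\ref{lem:shift} to be \emph{images} of $D$. All images lie in $\cF$. The choices are made so that
\begin{equation}\label{eq:fewcuts}
\text{given $C$, $i$ and an image $D'$, there are at most $2^{g-\Omega(g/\log n)}$ possibilities for $f$.}
\end{equation}

\noindent\textit{Case 1: $b\le g/(10\log n)$.}
Take $i=1$ and let every $D'$ be an image. By \eqref{eq:cheap}, the set $S\setminus B$ costs at most $g/2$, and it determines $f$.

\medskip\noindent\textit{Case 2: $b>g/(10\log n)$.}
Each $x\in S\setminus B$ has at least $n/4$ neighbors outside $C$, and these lie in $G$. So we can choose $i$ such that $x-\e_i\in Q$ for at least $b/4$ points $x\in S\setminus B$. Declare $D'$ an image if it omits at least $b/8$ of these points $x-\e_i$. Put
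\[Y=\{x\in L_{k+1}:x_i=0\text{ or }x-\e_i\in D'\},\qquad C'=(C\cap L_k)\cup(S\cap Y).\]
These sets depend only on $C$, $i$ and $D'$, and $D_{k+1}\sub Y$ by Lemma~\ref{lem:shift}(b).

We claim that $C'\setminus I_f$ is a minimal vertex cover of $\Sigma_k[C']$, that is, each of its vertices has a neighbor in $C'\cap I_f$. For an upper vertex this holds because $f$ is closed. A lower vertex $y\in C'\setminus I_f$ has a neighbor outside $C$, so it lies on a boundary edge. By \eqref{eq:fit} it has a neighbor $x\in D_{k+1}$, and the edge $yx$ is not in $\nabla f$. Hence $x\in B\cap Y\sub C'\cap I_f$, proving the claim.

By \eqref{eq:cont}, this cover has size at most $|C\setminus I_f|-b/8\le g-g/(100\log n)$. Together with $C$ it determines $G$, and so $f$. Observation~\ref{obs:cover} now gives \eqref{eq:fewcuts}.

\medskip
Let each $D$ send weight $2^{-|Q|}$ to each of its images, so that it sends at least $1/2$ in total. Fix $D'$, $f$ and $i$, and let $B^0=\{x\in B:x_i=0\}$. Since $f=f_D$ on $R_0$, we have $\{x\in D_{k+1}:x_i=0\}\sub B^0$. By Lemma~\ref{lem:shift}(c) and Corollary~\ref{cor:face}, at most $2^{|B^0|+O(\tau n^{-1/5})}$ downsets $D$ are consistent with these data. By \eqref{eq:Q}, each of them sends weight $2^{-g-|B^0|}$ to $D'$. Therefore the total weight received by any $D'\in\cF$ is at most
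\[|\cC|\cdot n\cdot2^{g-\Omega(g/\log n)}\cdot2^{-g+O(\tau n^{-1/5})}=2^{-\Omega(g/\log n)},\]
and the lemma follows.\qed

\section{Flatness and slow mixing -- proof of Theorems~\ref{thm:flat} and~\ref{thm:mix}}\label{sec:flat}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
Let $D$ be the downset generated by $A$, and let $\delta>0$ be small in terms of $\eps$. Put $\theta_k^*=\theta_{2m-k}(D^*)$. This is the proportion of points of $L_k$ that have a lower neighbor outside $D$.

We first show that for each $k$ with $|k-m|\le t$, the implication
\begin{equation}\label{eq:dual}
\theta_k^*<\delta\quad\Longrightarrow\quad\theta_{k-1}>1-8\delta
\end{equation}
fails with probability at most $\exp(-\Omega_\delta(\ell/n^2))$. Condition on $D\setminus L_k$ and suppose $\theta^*_k<\delta$. The points $x\in L_k$ with $N^-(x)\sub D$ belong to $D$ independently, each with probability $1/2$ or $1$. All but at most $6\delta\ell_k$ points of $L_{k-1}$ have at least $n/6$ such upper neighbors. So the conditional mean of $\theta_{k-1}$ is at least $1-7\delta$. Each $x$ affects at most $n$ points, and the bounded differences inequality gives the claim.

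Let $k_0=\lfloor m\rfloor$ and $k_1=\lceil m-\frac12+\delta t\rceil$. Apply Theorem~\ref{thm:main}, with $\cF=\cJ$, to both $D$ and $D^*$. With probability at least $1-\frac12\exp(-t^{n-2}/n^3)$, \eqref{eq:dual} holds for all $k$ as above, and both $D$ and $D^*$ satisfy
\[\theta_k\notin[\delta,1-\delta]\quad(k_0\le k\le k_1),\qquad\theta_{k_1}<\delta .\]
On this event we find $K$ with $|K-m|\le\frac12+\delta t$ such that
\begin{equation}\label{eq:K}
\theta_{K-1}>1-8\delta\qquad\text{and}\qquad\rho_{K+1}<\delta .
\end{equation}
\begin{itemize}
\item If $\theta_{k_0}(D)>1-\delta$, let $K$ be the first index with $\theta_K(D)<\delta$.
\item If $\theta_{k_0}(D^*)>1-\delta$, the same choice for $D^*$, reflected, gives $K$ with $\theta_K^*<\delta$ and $\theta^*_{K+1}>1-\delta$. The second inequality implies $\rho_{K+1}<\delta$, and \eqref{eq:dual} applies.
\item Otherwise $\theta_{\lfloor m\rfloor}<\delta$ and $\theta^*_{\lceil m\rceil}<\delta$. Take $K=\lceil m\rceil$, and use \eqref{eq:tele} and \eqref{eq:dual}.
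\end{itemize}
Summing \eqref{eq:tele} over $k\ne K$ and using \eqref{eq:K}, we get $|A\setminus L_K|\le(1-\theta_{K-1}+\rho_{K+1})\ell\le9\delta\ell$. Finally, since $|\cJ|\ge2^\ell$, Lemma~\ref{lem:crude} gives an absolute constant $c_0>0$ such that $|A|\ge c_0\ell$ with probability at least $1-2^{-\ell/2}$. Taking $\delta$ small enough completes the proof.
\end{proof}

For $t\ge n$, we single out the central index $k=\lceil m-\eta t\rceil$ and the families
\begin{equation}\label{eq:F}
\cF_0=\{D:\theta_k(D)\le1/3\},\qquad\partial\cF_0=\{D\in\cF_0:\theta_k(D)\ge1/4\}.
\end{equation}
The family $\cF_0$ is decreasing, so Theorem~\ref{thm:main} gives
\begin{equation}\label{eq:bottleneck}
|\partial\cF_0|\le\exp(-t^{n-2}/n^2)\,|\cF_0| .
\end{equation}
Adding a point changes $\theta_k$ by at most $n/\ell_k<1/12$. So a path in the Hasse diagram of $\cJ$ can leave $\cF_0$ only from $\partial\cF_0$.

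\begin{proof}[Proof of Theorem~\ref{thm:mix}]
If $D\in\cF_0$, then $\rho_{k+1}(D)\le1/3$. Since $k+1\le m$, it follows that $\theta_k(D^*)\ge\rho_{2m-k-1}(D^*)\ge2/3$. Hence $|\cF_0|\le|\cJ|/2$.

Start the dynamics from the uniform distribution on $\cF_0$. The transition matrix is symmetric, so at all times every state has probability at most $1/|\cF_0|$. By \eqref{eq:bottleneck}, the probability of leaving $\cF_0$ within $\exp(t^{n-2}/n^3)$ steps is $o(1)$. Up to that time, the total variation distance from the uniform distribution is at least $1/2-o(1)$.
\end{proof}

The dynamics preserves inclusion under the natural coupling. So the chain started from the empty downset also stays in $\cF_0$ for this long with high probability. For fixed $n$, it is stuck $\Omega(t)$ layers below the middle.

\section{Proof of Theorem~\ref{thm:sperner}}\label{sec:sperner}

\begin{proof}[Proof of (b)]
Let $c=10^{-4}$ and $t\le2^{cn}$. Suppose $\cJ_r$ is a maximum antichain of $\cJ$. By duality we may assume $r\le t^n/2$. We will find a subfamily of $\cJ_{r-1}$ that is larger than its upper shadow. Exchanging the two produces a larger antichain, which is a contradiction.

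Let $k=\lfloor0.49(t-1)n\rfloor$. Hoeffding's inequality gives $|L_{\le k}|\le e^{-2cn}t^n$. If $r\le|L_{\le k}|$, then $\log|\cJ_r|\le rn\log t=o(\ell)$, whereas $|\cJ_r|\ge2^\ell/(t^n+1)$. So $r>|L_{\le k}|$.

Let $a=\lfloor n/10\rfloor$. For an upset $V$ of $[t]^a$, define an upset of $[t]^n$ by
\[U=\{x\in L_{\ge k}:(x_1,\dots,x_a)\in V\},\]
and put $N=|U_k|$ and $\psi=t^n-|U|+3N/4$. Then $\psi<r$ when $V=[t]^a$, and $\psi=t^n$ when $V=\emptyset$. Deleting a minimal element of $V$ changes $\psi$ by at most $t^{n-a}$. So we can fix $V$ with $r-t^{n-a}\le\psi\le r$. Then $|U|\ge t^n/2$, and hence $|V|\ge t^a/2$.

Let $b=\lfloor n/20\rfloor$. By Chebyshev's inequality, at least $t^{n-b}/4$ vectors in $[t]^{n-b}$ begin with an element of $V$ and have coordinate sum within $t\sqrt n$ of $(t-1)(n-b)/2$. Each of them extends to a point of $U_k$. Thus $t^{n-a}=o(N)$, and
\[q:=t^n-|U|+N-r=(1/4+o(1))N.\]
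Note also that every $x\in U$ with $|x|>k$ has at least $0.49n-a\ge n/3$ lower neighbors in $U$.

Call $B\sub U_{k+1}$ \emph{$s$-sparse} if every point of $U_{k+1}$ is within $\ell^1$ distance $2$ of at most $s$ points of $B$. Write $\partial B=N^-(B)\cap U$. Let $\cA(s,q)$ be the family of downsets
\[([t]^n\setminus U)\cup Y\cup B,\qquad\text{where $B$ is $s$-sparse,}\quad\partial B\sub Y\sub U_k,\quad|Y|+|B|=N-q .\]
A given $s$-sparse set $B$ occurs in
\[W_q(B)=\binom{N-|\partial B|}{q+|B|}\]
of them. Take $s=\lfloor n/10\rfloor$. Then $\cA(s,q+1)\sub\cJ_{r-1}$, and its upper shadow is contained in $\cA(s+1,q)$. Indeed, a point of $U_{k+2}$ cannot be added, since it has more than $s$ lower neighbors in $U$ at mutual distance $2$, and higher points of $U$ cannot be added either. It remains to show that $|\cA(s,q+1)|>|\cA(s+1,q)|$.

Let $B$ be $(s+1)$-sparse. Two points share at most one lower neighbor, so each $x\in B$ has at least $n/3-s\ge n/5$ lower neighbors in $U$ outside $\partial(B\setminus\{x\})$. Hence $|B|\le5N/n$. For $N'\le N$ and $q'\ge N/5$ we have
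\[\binom{N'-d}{q'+1}\le5\binom{N'-d}{q'}\le5(4/5)^d\binom{N'}{q'} .\]
Therefore $W_q(B)\le\mu W_q(B\setminus\{x\})$, where $\mu=5(4/5)^{n/5}$.

It follows that for a uniformly random member of $\cA(s+1,q)$, we have $\PP(B\supseteq X)\le\mu^{|X|}$ for every $X$. So $B$ fails to be $s$-sparse with probability at most $t^n(n^2\mu)^{s+1}=o(1)$. Also $\E|\partial B|\le n\mu|U_{k+1}|\le n^2\mu N=o(N)$. Thus with probability $1-o(1)$, the set $B$ is $s$-sparse and $|\partial B|\le N/10$. For such $B$,
\[\frac{W_{q+1}(B)}{W_q(B)}=\frac{N-|\partial B|-q-|B|}{q+|B|+1}\ge2 .\]
Hence $|\cA(s,q+1)|\ge(2-o(1))|\cA(s+1,q)|>0$, as required.
\end{proof}

\begin{proof}[Proof of (a)]
By (b) we may assume $t\ge n$. Let $k$ and $\cF_0$ be as in \eqref{eq:F}. We first show that
\begin{equation}\label{eq:volume}
|\{D\in\cF_0:|D|\ge\lfloor t^n/2\rfloor\}|\le\exp(-t^{n-2}/n^2)\,|\cF_0| .
\end{equation}
Let $j=\lceil m\rceil$, and let $\cU$ be the increasing event $|D\cap L_{\ge j}|\ge\eta t\ell/4$. A member of $\cF_0$ misses at least two thirds of each of the layers $L_{k+1},\dots,L_{j-1}$, which amounts to $(2/3-o(1))\eta t\ell$ points. Since $|L_{<j}|\le t^n/2$, every $D$ counted in \eqref{eq:volume} lies in $\cU$. The FKG inequality \cite{FKG} for the uniform measure on the distributive lattice $\cJ$ says that increasing events are positively correlated. It gives
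\[\PP(\cU\mid\cF_0)\le\PP(\cU)\le\PP(\cU\mid D\supseteq L_{<j}).\]

There are at least $2^{\ell_j}$ downsets $E\supseteq L_{<j}$. By Lemma~\ref{lem:floor}, all but a proportion $\exp(-t^{n-2}/n^2)$ of them have $g(E)\le\ell n^{-7/6}$. Lemma~\ref{lem:iso} with $\theta=1$, together with log-concavity, shows that $\ell_i/\ell_{i+1}\ge1+\Omega(\eta^2/(tn))$ for $m+\eta^2t\le i\le h$. For these $i$, the normalized matching property gives $g(f_{E,i})=\Omega(\eta^2|E_{i+1}|/(tn))$. So if $g(E)\le\ell n^{-7/6}$, then
\[|E\cap L_{\ge j}|\le(\eta^2t+2)\ell+O\bigl(\eta^{-2}n^{-1/6}t\ell\bigr)+tn\ell_h=o(\eta t\ell),\]
and $E\notin\cU$. This proves \eqref{eq:volume}.

Choose $r$ with $|\cF_0\cap\cJ_r|\ge|\cF_0|/(t^n+1)$. By \eqref{eq:volume}, $r<\lfloor t^n/2\rfloor$. If $\cJ$ were Peck, then by \cite[Lemma 1.1]{St} there would be $|\cJ_r|$ disjoint saturated chains from $\cJ_r$ to $\cJ_{t^n-r}$. Each of these chains that starts in $\cF_0$ contains a member of $\partial\cF_0$ or a member of $\cF_0$ of size $\lfloor t^n/2\rfloor$. By \eqref{eq:bottleneck} and \eqref{eq:volume}, we would have $1/(t^n+1)\le2\exp(-t^{n-2}/n^2)$, which is false.
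\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AGP} A. Adhikari, R. Gheissari and R. Peled. On the rigidity of sloped height functions in $d\ge3$ and non-crossing surfaces. arXiv:2609.01499.
\bibitem{An} I. Anderson. On the divisors of a number. \emph{J. London Math. Soc.} 43 (1968).
\bibitem{Br} A. Broder. On the resemblance and containment of documents. In \emph{Compression and Complexity of Sequences}, 1997.
\bibitem{CL} G. Clements and B. Lindstr\"om. A generalization of a combinatorial theorem of Macaulay. \emph{J. Combin. Theory} 7 (1969).
\bibitem{CLP} H. Cohn, M. Larsen and J. Propp. The shape of a typical boxed plane partition. \emph{New York J. Math.} 4 (1998).
\bibitem{Ea} E. Early. Order ideals in a product of chains. \emph{Australas. J. Combin.} 73 (2019).
\bibitem{FRT} V. Falgas-Ravry, E. R\"aty and I. Tomon. Dedekind's problem in the hypergrid. arXiv:2310.12946.
\bibitem{FKG} C. Fortuin, P. Kasteleyn and J. Ginibre. Correlation inequalities on some partially ordered sets. \emph{Comm. Math. Phys.} 22 (1971).
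\bibitem{GK} D. Galvin and J. Kahn. On phase transition in the hard-core model on $\mathbb Z^d$. \emph{Combin. Probab. Comput.} 13 (2004).
\bibitem{GRS} S. Greenberg, D. Randall and A. Streib. Sampling biased monotonic surfaces using exponential metrics. arXiv:1704.07322.
\bibitem{HP} D. Hadas and R. Peled. On the critical fugacity of the hard-core model on regular bipartite graphs. arXiv:2603.27144.
\bibitem{JMP} M. Jenssen, A. Malekshahian and J. Park. On Dedekind's problem, a sparse version of Sperner's theorem, and antichains of a given size in the Boolean lattice. arXiv preprint, 2024.
\bibitem{JPS} M. Jenssen, J. Park and M. Sarantis. On the number of antichains in $\{0,1,2\}^n$. arXiv:2601.07650.
\bibitem{Kl} D. Kleitman. On Dedekind's problem: the number of monotone Boolean functions. \emph{Proc. Amer. Math. Soc.} 21 (1969).
\bibitem{KW} D. Kleitman and K. Winston. On the number of graphs without 4-cycles. \emph{Discrete Math.} 41 (1982).
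\bibitem{Ko} A. Korshunov. The number of monotone Boolean functions. \emph{Problemy Kibernet.} 38 (1981).
\bibitem{La} P. Lammers. A generalisation of the honeycomb dimer model to higher dimensions. arXiv:1905.13216.
\bibitem{LT} B. Laslier and F. Toninelli. The mixing time of the lozenge tiling Glauber dynamics. \emph{Ann. H. Lebesgue} 6 (2023).
\bibitem{LMN} J. Linde, C. Moore and M. Nordahl. An $n$-dimensional generalization of the rhombus tiling. \emph{DMTCS Proceedings} AA (2001), 23--42.
\bibitem{LRS} M. Luby, D. Randall and A. Sinclair. Markov chain algorithms for planar lattice structures. \emph{SIAM J. Comput.} 31 (2001).
\bibitem{MS} G. Moshkovitz and A. Shapira. Ramsey theory, integer partitions and a new proof of the Erd\H os--Szekeres theorem. \emph{Adv. Math.} 262 (2014).
\bibitem{Pe} R. Peled. High-dimensional Lipschitz functions are typically flat. \emph{Ann. Probab.} 45 (2017).
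\bibitem{Pr82} R. Proctor. Representations of $\mathfrak{sl}(2,\mathbb C)$ on posets and the Sperner property. \emph{SIAM J. Algebraic Discrete Methods} 3 (1982).
\bibitem{Pr90} R. Proctor. Solution of a Sperner conjecture of Stanley with a construction of Gelfand. \emph{J. Combin. Theory Ser. A} 54 (1990).
\bibitem{RT} D. Randall and P. Tetali. Analyzing Glauber dynamics by comparison of Markov chains. \emph{J. Math. Phys.} 41 (2000).
\bibitem{Sa} A. Sapozhenko. The number of antichains in multilevelled ranked posets. \emph{Discrete Math. Appl.} 1 (1991).
\bibitem{St} R. Stanley. Weyl groups, the hard Lefschetz theorem, and the Sperner property. \emph{SIAM J. Algebraic Discrete Methods} 1 (1980).
\bibitem{Ti} \'A. Tim\'ar. Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.} 141 (2013).
\bibitem{Wi} D. Wilson. Mixing times of lozenge tiling and card shuffling Markov chains. \emph{Ann. Appl. Probab.} 14 (2004).
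\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:slices}}\label{app:slices}

Let $\xi$ be uniform on $\{0,\dots,t-1\}-(t-1)/2$, so that $\E\xi^2=(t^2-1)/12$. Let
\[\varphi(u)=\E\cos(u\xi)=\frac{\sin(tu/2)}{t\sin(u/2)}.\]
By Fourier inversion,
\[\ell'_j=\frac{t^{n-1}}{2\pi}\int_{-\pi}^\pi\varphi(u)^{n-1}\cos\bigl((j-m')u\bigr)\,du .\]
For $|u|\le\pi/t$, the value $\varphi(u)$ lies between $1-u^2\E\xi^2/2\ge1/2$ and $1-u^2\E\xi^2/3$, so $\varphi(u)=\exp(-\Theta(t^2u^2))$. For $\pi/t\le|u|\le\pi$, we have $|\varphi(u)|\le\min\{2^{-1/2},\pi/(t|u|)\}$. Hence for $r\in\{0,2,4\}$, both $\int\varphi^{n-1}u^r\,du$ and $\int|\varphi|^{n-1}u^r\,du$ are $\Theta((t\sqrt n)^{-r-1})$.

Put $A_r=\frac{t^{n-1}}{2\pi}\int_{-\pi}^{\pi}\varphi^{n-1}u^r\,du$ and substitute $\cos z=1-z^2/2+O(z^4)$. This gives the estimate for $\ell'_j$. The last statement follows from $\ell_k=\sum_{s=0}^{t-1}\ell'_{k-s}$.\qed

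\section{Proof of Lemma~\ref{lem:weights}}\label{app:weights}

For $v\in[t]^n$ define
\[d(v)=\sum_iv_i(t-v_i),\qquad d_0=nt^2/12,\qquad\lambda(v)=\max\{d_0-d(v),0\}/n .\]
The function $d$ changes by at most $t$ along an edge. For the edge $e$ from an upper vertex $x$ to $x-\e_i$, set
\[p_e=\frac{x_i(t-x_i)+\lambda(x)}{d(x)+\lambda(x)|N^-(x)|}.\]
Then (a) holds. The numerator is at most $t^2/3$, and the denominator lies in $[nt^2/36,\,nt^2/4]$. So $p_e\le12/n$, and $e$ is heavy whenever the numerator is at least $t^2/200$.

\medskip\noindent\textit{Proof of (c).}
Let $d^*=\sum_{i\ge3}v_i(t-v_i)$. If $t<100$, then every numerator is at least $t-1\ge t^2/200$. If $d^*\le nt^2/25$, then every $x$ within distance $8$ of $v$ has $d(x)\le nt^2/20$, and so $\lambda(x)\ge t^2/30$. In these two cases any disjoint sets of coordinates that can be raised and lowered, respectively, will do.

Otherwise at least $2n/25$ indices $i\ge3$ have $v_i(t-v_i)\ge t^2/50$. Since $t\ge100$, these also have $(v_i+1)(t-1-v_i)\ge t^2/100$. Choose $P^+$ and $P^-$ among them.

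\medskip\noindent\textit{Proof of (b).}
For $y\in L_k$ put $w_i=(y_i+1)(t-1-y_i)$, $s_i=t-2-2y_i$ and $u=\sum_iw_i$. Direct calculation gives
\begin{equation}\label{eq:sl2}
u=d(y)+2(m-k),\qquad d(y+\e_i)=u+\beta+s_i .
\end{equation}
Call $y$ \emph{regular} if $d(y)\ge nt^2/10$.

For $a$ uniform in $[t]$, the mean of $a(t-a)$ is $(t^2-1)/6\ge t^2/8$. A point of $L_k$ is determined by any $n-1$ of its coordinates. So by Hoeffding's inequality there are at most $e^{-\Omega(n)}t^{n-1}$ irregular points, and at most $e^{-\Omega(n)}t^{n-2}$ of them have a coordinate in $\{0,t-1\}$. For the latter we use $p(y)\le12$.

For any other irregular $y$, every upper neighbor has $n$ lower neighbors. Put $d_1=\max\{d(y),d_0\}$. The denominators of the edges at $y$ are at least $d_1-t$, and by \eqref{eq:sl2} their numerators sum to at most $d_1+2(m-k)+t\le d_1+3t$. So $p(y)\le1+O(1/(nt))$. In total, the irregular points contribute at most $e^{-\Omega(n)}\tau$ to $\Delta_k$.

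If $y$ is regular, then $\lambda$ vanishes on its upper neighbors, and
\[p(y)=\sum_{i:\,y_i<t-1}\frac{w_i}{u+\beta+s_i}.\]
This is at most $1$ when $\beta\ge t$, which settles the case $k\ge m+t$. When $\beta<t$ we have $u=\Theta(nt^2)$, and expanding gives
\[p(y)-1=-\frac\beta u-\frac1{u^2}\sum_i\phi(y_i)+O\Bigl(\frac1{n^2t^2}\Bigr),\qquad\phi(a)=(a+1)(t-1-a)(t-2-2a).\]
The first term contributes $O(\eta\tau)$ to $\Delta_k$, and nothing if $k\ge m$. The last contributes $O(\tau/n)$.

For the middle term, note that $\phi(t-2-a)=-\phi(a)$ and $\phi(t-1)=0$, so $\phi$ has mean zero on $[t]$. Also $|\phi|\le t^3$. The map $y\mapsto(y_2,\dots,y_n)$ is injective on $L_k$, so the Cauchy--Schwarz inequality gives
\[\sum_{y\in L_k}\Bigl|\sum_i\phi(y_i)\Bigr|\le\ell t^3+\bigl(\ell\cdot t^{n-1}\cdot nt^6\bigr)^{1/2}=O(n^{3/4}t^3\ell).\]
The middle term therefore contributes $O(n^{-1/4}\tau)$.\qed

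\end{document}
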